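\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\begin{document}

\title[Allen-Cahn minimizers and strictly minimizing cones]{On entire minimizers of a vector-valued Allen-Cahn system asymptotic to a strictly minimizing cone}
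\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every strictly minimizing hypercone with an isolated singularity is the blow-down of a one-parameter family of entire minimizers of the Allen-Cahn system. The multi-well potential is only required to have two wells joined by a nondegenerate minimizing heteroclinic, and no symmetry is imposed on the potential or on the cone. In particular, each such system has two-phase minimizers that are not one-dimensional in every dimension $n\geq8$. A calibration and a slicing argument determine the minimal energy in a large ball up to a bounded error. An iteration over decreasing scales then locates the diffuse interface up to a distance that vanishes at infinity.
\end{abstract}

\maketitle

\section{Introduction}

Entire minimizers of the scalar Allen-Cahn equation
\[
 \Delta u=W'(u),\qquad u:\R^n\to\R,
\]
are the diffuse counterparts of area-minimizing hypersurfaces. One half of this correspondence comes from $\Gamma$-convergence \cite{Modica}: the blow-downs of a minimizer are area-minimizing boundaries. For $n\leq7$ these are hyperplanes \cite{Simons}, and Savin \cite{Savin} proved that the minimizer itself is then one-dimensional. For $n\geq8$ there are singular minimizing cones \cite{BDG}, and the other half of the correspondence becomes a question:
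\begin{center}
\emph{Which area-minimizing hypercones are blow-downs of entire minimizers?}
\end{center}

Saddle solutions vanishing on the Simons cone were constructed by Cabr\'e and Terra \cite{CT}. Pacard and Wei \cite{PW} obtained stable solutions from strictly minimizing, strictly stable cones. Liu, Wang and Wei \cite{LWW} produced minimizers for the strictly minimizing Lawson cones, and Lee and Sarnataro \cite{LS} have recently proved a uniqueness theorem for the minimizers asymptotic to the Simons cone. The monotone solutions of del Pino, Kowalczyk and Wei \cite{dPKW} are also minimizers, asymptotic to the cylinder over that cone. Both in \cite{LWW} and for the solutions of \cite{dPKW}, minimality rests on the comparison principle, applied to an ordered family of solutions.

No such argument is available for the system
\begin{equation}\label{system}
 \Delta u=W_u(u),\qquad u:\R^n\to\R^m,
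\end{equation}
where $W\geq0$ has finitely many zeros. The sharp-interface limit is now a weighted minimal partition problem \cite{Baldo}. Entire minimizers with a singular blow-down have been found for planar junctions. The triple junction is due to Alikakos and Geng \cite{AG} and to Sandier and Sternberg \cite{SS}, and the four-junction to Alikakos, Fusco and Geng \cite{AFG}. With two phases there are the layered solutions of \cite{ABG,Schatzman}, which need two different heteroclinics and have a flat blow-down. To our knowledge, for a general system it has not been known whether the Simons cone, or any other singular two-phase cone, is the blow-down of a minimizer.

There is an essential difference between a junction and a hypercone. A small change of the boundary values moves the junctions above, but it can destroy the vertex of a hypercone. Indeed, by Hardt and Simon \cite{HS} both sides of the cone are foliated by smooth minimizing hypersurfaces. If $r^{-\gamma}$ is the rate at which these approach the cone, then $\gamma>1$, and a displacement of size $\delta$ on the unit sphere opens the vertex at the scale $\delta^{1/(1+\gamma)}$. Formally, curvature displaces a transition layer of width $\e$ by $\delta\sim\e^2$. The vertex would then open at a scale much larger than $\e$, and a blow-up at scale $\e$ would miss the cone. For this reason the energy has to be controlled much more precisely than for junctions.

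We now describe the setting. The energy is
\[
 J(u;\Omega)=\int_\Omega\Big(\frac12|Du|^2+W(u)\Big)\,dx,
\]
and $u$ is an \emph{entire minimizer} if $J(u;\Omega)\leq J(v;\Omega)$ whenever $\Omega\subset\R^n$ is bounded and open and $v-u\in H^1_0(\Omega;\R^m)$. Our hypotheses on the potential, with $m\geq1$, are the following.
\begin{enumerate}[label=\textup{(W\arabic*)},leftmargin=2.8em]
\itemsep0.5em
\item $W\in C^\infty(\R^m;[0,\infty))$ has finitely many zeros, $W_{uu}$ is positive definite at each of them, and $v\cdot W_u(v)>0$ for large $|v|$.
\item Two zeros $a_-\neq a_+$ are joined by a heteroclinic $U$, $U(\pm\infty)=a_\pm$, which minimizes $\int_\R(\frac12|v'|^2+W(v))\,dt$ among all maps with these limits. Moreover $U$ is nondegenerate: the kernel of
\[
 \cL=-\frac{d^2}{dt^2}+W_{uu}(U)
\]
in $L^2(\R;\R^m)$ is spanned by $U'$.
\end{enumerate}

By a \emph{regular hypercone} we mean the cone $\cC\subset\R^n$ over a smooth closed embedded hypersurface $\Sigma\subset\mathbb S^{n-1}$ other than an equator. Following \cite{HS}, an area-minimizing regular hypercone is \emph{strictly minimizing} if there is $c>0$ with the following property. For small $\varrho>0$, every integral current that has the same boundary as $\cC\cap B_1$ and avoids $B_\varrho$ has mass at least $\mathcal H^{n-1}(\cC\cap B_1)+c\varrho^{n-1}$. Such a cone has a connected link and divides $\R^n$ into two open cones $E_\pm$. We write $t(x)$ for the signed distance to $\cC$, positive in $E_+$, and $u_\cC=a_-\mathbf 1_{E_-}+a_+\mathbf 1_{E_+}$.

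\begin{theorem}[Entire minimizers with a prescribed cone]\label{thm:main}
Assume \textup{(W1)} and \textup{(W2)}, and let $\cC\subset\R^n$, $n\geq8$, be a strictly minimizing regular hypercone. Then \eqref{system} has bounded smooth entire minimizers $u_\lambda$, $\lambda\in\R$, no two of which are equal up to a translation, with the following property. For every $\lambda$ and every $\alpha>0$ there is $C$ such that
\begin{equation}\label{main:uniform}
 |u_\lambda(x)-U(t(x))|\leq C(1+|x|)^{-1+\alpha},\qquad x\in\R^n,
\end{equation}
where $U$ is translated so that $\int_\R t|U'|^2dt=0$. Moreover the full blow-down of $u_\lambda$ is $u_\cC$:
\begin{equation}\label{main:blowdown}
 \int_{B_1}|u_\lambda(Rx)-u_\cC(x)|\,dx\leq\frac CR,\qquad R\geq1.
\end{equation}
\end{theorem}

The Simons cone and, more generally, the minimizing isoparametric hypercones are strictly minimizing \cite{HS,Lawlor,TZ}. A minimizer remains one when dummy variables are added. We therefore have the following consequence.

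\begin{corol}
For every potential satisfying \textup{(W1)} and \textup{(W2)} and every $n\geq8$, there is an entire minimizer on $\R^n$ whose blow-down contains only the phases $a_\pm$ and which is not one-dimensional.
\end{corol}

\begin{rmk}[On the hypotheses]
The heteroclinic in (W2) need not be the only minimizing one, and no strict triangle inequality between surface tensions is required. For $m=1$, (W2) holds for any two consecutive zeros of $W$. In that case Theorem \ref{thm:main} extends the existence result of \cite{LWW} from Lawson cones to all strictly minimizing regular hypercones, whether strictly stable or not. We do not treat degenerate heteroclinics, or non-product cones with non-isolated singularities such as those of \cite{Cui}. Nor do we treat regular minimizing hypercones that are not strictly minimizing, of which we know no example.
\end{rmk}

\medskip
\noindent\textbf{Main ideas of the proof.}
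We adopt the strategy of \cite{AFG}, which builds on \cite{AF,AG}. The comparison principle is replaced by matching upper and lower energy bounds, obtained by slicing. These bounds localize the interface, and an iteration on shrinking balls improves the localization down to the width of the layer.

We first construct a map $V$ that solves \eqref{system} up to an error $O(|x|^{-n})$, and minimize $J$ in $B_R$ with the boundary values of $V$. The main estimate is
\begin{equation}\label{intro:tight}
 J(V;B_R)-C\leq J(u_R;B_R)\leq J(V;B_R),
\end{equation}
with $C$ independent of $R$. On the unit ball, with $\e=1/R$, this is an error $O(\e^{n-1})$, the area of the cone in a ball of radius $\e$. The Hardt-Simon calibration by itself gives \eqref{intro:tight} only with an error of order about $R^{n-3}$.

To remove this loss we slice a thin neighborhood of $\cC$ by normal segments of length $2\ell$, where $\ell=r^{9/20}$. On a good slice, $u_R$ is close to a translate of $V$. There we expand the energy around $V$ and use a Hardy inequality for the Jacobi operator. On the bad slices we use the calibration. The two estimates are joined by a single divergence term. Strict minimality gives this term a favorable sign on the bad slices, where it contributes $\ell^2/(r^2\log r)$, more than the calibration loses.

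The remainder terms in the lower bound confine the interface to a distance $O(|x|^{4/9})$ from $\cC$, and show that all distant slices are good. We then fix a distant point of $\cC$ and follow the mean position of the interface on geometrically shrinking balls around it. At each step a competitor is glued in at a good radius. The changes of position are summable, and the iteration stops at a radius of order one. This gives \eqref{main:uniform}.

Several ingredients are classical. The construction of $V$ is a matched asymptotic expansion as in \cite{dMS}. The calibrated energy density \eqref{excess} is the static form of the relative entropy of \cite{FLS,LL}. The decay estimate in the iteration is of Morrey-Campanato type. Finally, Proposition \ref{prop:lower} can be viewed as a diffuse version of the quantitative minimality inequalities for cones in \cite{DPM,Niu}.

Section \ref{sec:prelim} collects what we need about the heteroclinic and the cone. The map $V$ is constructed in Section \ref{sec:data}, and the energy bounds are proved in Section \ref{sec:energy}. Section \ref{sec:loc} contains the localization and the good-radius estimate, which is iterated in Section \ref{sec:proof}.

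\section{Preliminaries}\label{sec:prelim}

The constants $c,C>0$ may depend on $W$, $U$, $\cC$ and the map $V$ of Section \ref{sec:data}, but not on the other maps under consideration. We fix a smooth nonincreasing function $\vartheta$ with $\vartheta=1$ on $[0,\frac12]$ and $\vartheta=0$ on $[1,\infty)$.

\subsection{One-dimensional estimates}
Let $d_W$ be the geodesic distance on $\R^m$ with length element $\sqrt{2W(v)}\,|dv|$. It is standard \cite{AFS} that $U$ converges exponentially at $\pm\infty$, with all its derivatives, and that
\[
 \sigma:=d_W(a_-,a_+)=\int_\R\Big(\frac12|U'|^2+W(U)\Big)dt=\int_\R|U'|^2\,dt.
\]
We normalize $\int t|U'|^2dt=0$. For $v$ in a fixed bounded set,
\begin{equation}\label{dW}
 c|v-a_\pm|^2\leq\min\{d_W(a_\pm,v),\sigma\}\leq C|v-a_\pm|^2.
\end{equation}
Let $\Phi$ denote either of the functions
\[
 \Phi_-=\min\{d_W(a_-,\cdot),\sigma\},\qquad \Phi_+=\sigma-\min\{d_W(a_+,\cdot),\sigma\}.
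\]
Then $0=\Phi(a_-)\leq\Phi\leq\Phi(a_+)=\sigma$. For Lipschitz $u$ we have, almost everywhere and in every direction $z$,
\begin{equation}\label{chain}
 |\partial_z\Phi(u)|\leq\sqrt{2W(u)}\,|\partial_zu|.
\end{equation}

\begin{lemma}\label{lem:1d}
The operator $\cL$ has a continuous inverse on the space of Schwartz functions orthogonal to $U'$. If $L$ is large, then for every interval $I\supset(-L,L)$ and every $\xi\in H^1(I;\R^m)$,
\[
 \int_I\big(|\xi'|^2+W_{uu}(U)\xi\cdot\xi\big)dt+\Big(\int_I\xi\cdot U'dt\Big)^2\geq c\|\xi\|_{H^1(I)}^2.
\]
\end{lemma}

\begin{proof}
By (W1) and (W2), $\cL\geq0$, and $0$ is a simple eigenvalue below the essential spectrum. This gives the inequality for $I=\R$ and the invertibility in $L^2$. Since $W_{uu}(U)$ is uniformly positive for large $|t|$, weighted energy estimates show that the inverse preserves rapid decay.

For general $I$, take $\zeta_1^2+\zeta_2^2=1$ with $\zeta_1$ supported in $(-L,L)$, $\zeta_1=1$ on $(-L/2,L/2)$ and $|\zeta_i'|\leq C/L$. Apply the case $I=\R$ to $\zeta_1\xi$, and the positivity of $W_{uu}(U)$ to $\zeta_2\xi$. The errors are $o(1)\|\xi\|_{H^1(I)}^2$ as $L\to\infty$.
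\end{proof}

\subsection{The cone and its calibration}
Points of $\cC\setminus\{0\}$ are denoted by $p$, and $r=|p|$. Let $\nu$ be the unit normal pointing into $E_+$, let $A$ be the second fundamental form, and let $L_\cC=\Delta_\cC+|A|^2$ be the Jacobi operator. In a conical neighborhood of $\cC$ we use the coordinates $x=p+t\nu(p)$. The operators $\nabla$ and $\dv$ act on $\cC$ at fixed $t$, while $D$ is the Euclidean gradient.

The Euclidean metric is $dt^2+g_t$, where $g_t=g_0(1+O(|t|/r))$. We write $|\cdot|_t$, $\nabla^t$ and $\Delta_t$ for the norm, gradient and Laplacian of $g_t$. Since $\cC$ is minimal,
\begin{equation}\label{fermi}
 \begin{gathered}
 dx=\mu\,dt\,dp,\qquad \mu=\det(1-tA)=1-\tfrac12|A|^2t^2+O(|t|^3/r^3),\\
 \Delta=\partial_t^2+b\,\partial_t+\Delta_t,\qquad b=\mu_t/\mu=-|A|^2t+O(t^2/r^3),
 \end{gathered}
\end{equation}
and these expansions can be differentiated.

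Let $\varphi>0$ be the first eigenfunction of the Jacobi operator of $\Sigma$, extended with homogeneity zero. By stability there is a unique $\gamma\leq\frac{n-3}2$ with $L_\cC(r^{-\gamma}\varphi)=0$. Simons' eigenvalue estimate \cite{Simons} reads $\gamma(n-3-\gamma)\geq n-2$, so $\gamma>1$. The cone is \emph{strictly stable} if $\gamma<\frac{n-3}2$. We put
\begin{equation}\label{jacobi}
 j=r^{-\gamma}\varphi\ \text{ if $\cC$ is strictly stable},\qquad j=r^{-\gamma}(\log r)\varphi\ \text{ otherwise}.
\end{equation}
In both cases $L_\cC j=0$.

\begin{proposition}[Hardt-Simon {\cite[(1.9), Theorems 2.1 and 3.2]{HS}}]\label{prop:HS}
There are smooth minimal hypersurfaces $S_\pm\subset E_\pm$, transversal to the rays from the origin, whose dilations foliate $E_\pm$. Outside a compact set, $S_\pm=\{t=\pm\psi_\pm(p)\}$, where for some $\alpha_0>0$
\[
 \psi_\pm=(b_\pm+b'_\pm\log r)\,r^{-\gamma}\varphi+O(r^{-\gamma-\alpha_0}).
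\]
Since $\cC$ is strictly minimizing, $b'_\pm=0<b_\pm$ if $\cC$ is strictly stable, and $b'_\pm>0$ otherwise.
\end{proposition}

By elliptic estimates this expansion can also be differentiated. Let $X$ be the unit normal field of the foliation, oriented so that $X=\nu$ on $\cC$. It is continuous on $\R^n\setminus\{0\}$ and weakly divergence free on $\R^n$. Transversality and the expansion give
\begin{equation}\label{star}
 \pm x\cdot X(x)\geq c\,|t(x)|\qquad\text{in }E_\pm.
\end{equation}
Near $\cC$ we write $X=X^0\partial_t+X'$, with $X'(p,t)\in T_p\cC$. From now on
\[
 \ell=r^{9/20}.
\]
The exponent is chosen so that $r^{4/9}\ll\ell\ll r^{1/2}$.

\begin{lemma}\label{lem:fields}
There are smooth tangent fields $Z_0,Z_1$ on $\cC$, defined for large $r$, with $|Z_i|\leq C/r$, such that for large $r$ and $|t|\leq\ell$
\begin{gather}
 |X^0-1|\leq C\frac{t^2}{r^2},\qquad |X'|\leq C\frac{|t|}r,\qquad |X'-tZ_0|\leq\frac{C\ell}{r\log^{3/2}r},\label{Xexp}\\
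 \dv Z_0-|Z_0|^2-|A|^2\geq-\frac{C}{r^2\log^2r},\qquad
 \dv Z_1-|Z_1|^2-|A|^2\geq\frac1{4r^2\log^2r},\label{hardy}\\
 \dv(Z_1-Z_0)\geq0,\qquad \dv\big(\ell^2(Z_1-Z_0)\big)\geq\frac{c\,\ell^2}{r^2\log r}.\label{gain}
\end{gather}
\end{lemma}

\begin{proof}
For $k\in\R$ let $Z^{(k)}=-\nabla\log(r^{-\gamma}(\log r)^k\varphi)$. From $L_\cC(r^{-\gamma}\varphi)=0$ one computes
\[
 \dv Z^{(k)}-|Z^{(k)}|^2-|A|^2=-\frac{k(n-3-2\gamma)}{r^2\log r}+\frac{k(1-k)}{r^2\log^2r}.
\]
Let $Z_i=Z^{(k_i)}$, where $(k_0,k_1)=(0,-1)$ if $\cC$ is strictly stable, and $(k_0,k_1)=(\frac{20}{11}(1+\gamma),\frac12)$ otherwise. This gives \eqref{hardy}. Since $Z_1-Z_0=(k_0-k_1)p/(r^2\log r)$ and $k_0>k_1$, we also get \eqref{gain}.

Suppose $(p,t)$ lies on the leaf $\varrho S_\pm$, and put $y=r/\varrho$. This leaf is the graph of $\pm\psi$, with $\psi(p)=\varrho\psi_\pm(p/\varrho)$. Hence $X'=-t\nabla\log\psi+O(t^2/r^2)$ and $X^0=1+O(t^2/r^2)$.

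In the strictly stable case, $-\nabla\log\psi=Z_0+O(y^{-\alpha_0}/r)$ and $y^{1+\gamma}\geq cr/\ell$, which proves \eqref{Xexp}. In the other case,
\[
 -\nabla\log\psi=Z^{(0)}-\frac p{r^2\log y}+O\Big(\frac1{r\log^2y}\Big),\qquad (1+\gamma)\log y=\log\frac r{|t|}+O\Big(\log\log\frac r{|t|}\Big).
\]
Now \eqref{Xexp} follows from $\log\frac r{|t|}=\frac{11}{20}\log r+\log\frac\ell{|t|}$ and $|t|\log\frac\ell{|t|}\leq\ell$.
\end{proof}

\subsection{Density estimate}
We shall use the vector version of the Caffarelli-C\'ordoba estimate; see \cite{AFdens} and \cite[Chapter 5]{AFS}.

\begin{proposition}\label{prop:density}
Let $u$ be a bounded entire minimizer, let $a$ be a zero of $W$, and let $\eta>0$ be smaller than the distance from $a$ to the other zeros. If $|B_1(x)\cap\{|u-a|>\eta\}|\geq\mu_0>0$, then $|B_\rho(x)\cap\{|u-a|>\eta\}|\geq c\rho^n$ for all $\rho\geq1$. Here $c>0$ depends only on $n,W,\eta,\mu_0$ and $\|u\|_\infty$.
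\end{proposition}

\section{Well-prepared boundary data}\label{sec:data}

For real $k$, let $\cS^k$ be the space of smooth functions $h$ on $\cC\cap\{r\geq1\}$ with $|\nabla^ih|=O(r^{-k-i+\alpha})$ for all $i$ and all $\alpha>0$. Let $\cT^k$ be the space of smooth $\R^m$-valued maps $\psi(p,t)$, $r\geq1$, $t\in\R$, with
\[
 \sup_t\,(1+|t|)^q|\nabla^i\partial_t^l\psi|=O(r^{-k-i+\alpha})\qquad\text{for all }q,i,l\text{ and all }\alpha>0.
\]
We write $V^h(p,t)=V(p,t-h)$, where $h$ is a number or a function of $p$, and
\[
 \cR(V)=\Delta V-W_u(V).
\]
To define $\Delta$ for all $t\in\R$, in this section we replace $t$ by $t\vartheta(|t|/\delta_0r)$ in the formula for $g_t$, with $\delta_0$ small. The expansions \eqref{fermi} remain valid.

\begin{lemma}\label{lem:improve}
Let $k\geq3$, $V-U\in\cT^1$ and $\cR(V)\in\cT^k$. If $h\in\cS^{k-2}$ and $\psi\in\cT^k$, then
\begin{equation}\label{linearize}
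 \cR(V^h+\psi)-\big[\cR(V)-(L_\cC h)U'-\cL\psi\big]\in\cT^{k+1}.
\end{equation}
Consequently there is $\widetilde V$ with $\widetilde V-V\in\cT^{k-2}$ and $\cR(\widetilde V)\in\cT^{k+1}$.
\end{lemma}

\begin{proof}
By the chain rule,
\begin{align*}
 \cR(V^h)={}&\cR(V)^h+\big(b(t)-b(t-h)-\Delta_th\big)V_t+(\Delta_t-\Delta_{t-h})V\\
 &-2\nabla^th\cdot\nabla V_t+|\nabla h|_t^2V_{tt},
\end{align*}
where the derivatives of $V$ are evaluated at $(p,t-h)$. Since $2k-2\geq k+1$, the last three terms and $\cR(V)^h-\cR(V)$ belong to $\cT^{k+1}$. By \eqref{fermi}, the second term equals $-(L_\cC h)U'$ modulo $\cT^{k+1}$. As $V^h-U\in\cT^1$, adding $\psi$ changes $\cR$ by $-\cL\psi$ modulo $\cT^{k+1}$. This proves \eqref{linearize}.

Next put $\beta=\sigma^{-1}\int\cR(V)\cdot U'dt\in\cS^k$, and extend $\beta$ smoothly to $\cC$ so that it vanishes near the vertex. The operator $r^2L_\cC$ is translation invariant in $\log r$. It is therefore an isomorphism between the Sobolev spaces with weight $r^\delta$, for all $\delta$ outside a discrete set, and the inverses for two weights agree if no exceptional value separates them \cite{LM}. Taking $\delta$ slightly larger than $2-k$, we obtain $h\in\cS^{k-2}$ with $L_\cC h=\beta$. By Lemma \ref{lem:1d} there is $\psi\in\cT^k$ with $\cL\psi=\cR(V)-\beta U'$. Set $\widetilde V=V^h+\psi$.
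\end{proof}

\begin{proposition}\label{prop:V}
For each $\lambda\in\R$ there is a map $V_\lambda(p,t)$, equal to $a_\pm$ for $\pm t\geq\ell/4$, such that
\begin{equation}\label{Vprop}
 V_\lambda-U\in\cT^1,\qquad\cR(V_\lambda)\in\cT^{n+1},\qquad V_\lambda-V_0+\lambda jU'\in\cT^{\gamma+1}.
\end{equation}
\end{proposition}

\begin{proof}
By the normalization of $U$ we can solve $\cL\psi_0=-tU'$. Then \eqref{fermi} gives $\cR(U+|A|^2\psi_0)\in\cT^3$, and finitely many applications of Lemma \ref{lem:improve} yield $V_0$.

Now use \eqref{linearize} with $k=\gamma+2$, $h=\lambda j$ and $\psi=0$. It shows that $\cR(V_0^{\lambda j})\in\cT^{\gamma+3}$. Further applications of Lemma \ref{lem:improve} yield $V_\lambda$, with $V_\lambda-V_0^{\lambda j}\in\cT^{\gamma+1}$. Since $\gamma>1$, this gives \eqref{Vprop}. Finally, for $\pm t>0$ replace $V_\lambda$ by $a_\pm+\vartheta(4|t|/\ell)(V_\lambda-a_\pm)$. The change belongs to every $\cT^k$.
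\end{proof}

We fix $\lambda$ and write $V=V_\lambda$. For large $|x|$ we regard $V$ as a map on $\R^n$, equal to $u_\cC$ away from $\cC$. There $\cR(V)$ is the residual for the Euclidean Laplacian. We extend $V$ smoothly to the remaining ball. We also fix $M\geq\sup|V|$ such that $v\cdot W_u(v)>0$ for $|v|\geq M$. From \eqref{fermi} and \eqref{Vprop},
\begin{equation}\label{f}
 V_{tt}-W_u(V)\in\cT^2,\qquad f:=(\mu V_t)_t-\mu W_u(V)=\mu\cR(V)-\dv(\mu\nabla^tV)\in\cT^3.
\end{equation}

\section{Energy bounds on large balls}\label{sec:energy}

In this section $u$ is any Lipschitz map with $|u|\leq M$ for which $w=u-V$ has compact support. We shall choose a small constant $\kappa$ and then a large radius $r_0$, both independent of $u$. Set
\[
 \cC_0=\cC\cap\{r>r_0\},\qquad I=(-\ell,\ell),\qquad \cU=\{p+t\nu(p):p\in\cC_0,\ t\in I\}.
\]
The segment of $\cU$ over $p$ is called a \emph{slice}, and $\|\cdot\|$ is the norm of $L^2(I)$. Put
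\[
 \mathsf d(p)=\min_{|s|\leq2\ell/3}\|u(p,\cdot)-V^s(p,\cdot)\|.
\]
A slice is \emph{adapted} if $\mathsf d<2\kappa$ and the minimum is attained at some $s$ with $|s|<2\ell/3$. In that case
\begin{equation}\label{decomp}
 u=V^s+\xi,\qquad |s|<\tfrac23\ell,\qquad \|\xi\|<2\kappa,\qquad\int_I\xi\cdot V_t^s\,dt=0.
\end{equation}

Since $\|V^s-V^{s'}\|\geq c\min\{1,|s-s'|\}$, every $s'$ with $\|u-V^{s'}\|<2\kappa$ lies within $C\kappa$ of $s$. On that range the second derivative of $\|u-V^{s'}\|^2$ in $s'$ is at least $\sigma$, if $\kappa$ is small. Hence $s$ is unique, the adapted slices form an open set, and $s$ is locally Lipschitz on this set. On adapted slices we write
\[
 \Xi=\|\xi\|^2+\|\xi_t\|^2+\|\nabla\xi\|^2,\qquad K=|\nabla s|^2+\Xi.
\]

Let $\cA\subset\cC_0$ be the open set of adapted slices with $\|\xi\|<\kappa$ and $|s|<\ell/4$. On all slices define
\begin{align*}
 \Theta&=\int_I(1+|t|)|w|^2dt+\ell^2\big(|w(p,\ell)|^2+|w(p,-\ell)|^2\big),\\
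 \cQ(u)&=\frac{\Theta}{r^2\log^2r}+\mathbf 1_\cA\Big(\Xi+\frac{|\nabla s|^2+s^2/r^2}{\log^2r}\Big)+\big(\|Du\|^2-C_1\big)_+,
\end{align*}
where $C_1$ is a sufficiently large constant. Finally, by \eqref{chain},
\begin{equation}\label{excess}
 e_X(u):=\frac12|Du|^2+W(u)-X\cdot D\Phi(u)\geq0.
\end{equation}

\begin{proposition}[Lower bound]\label{prop:lower}
If $w$ is supported in $\overline{B_R}$, then for both choices of $\Phi$
\[
 J(u;B_R)-J(V;B_R)\geq\int_{\R^n\setminus\cU}e_X(u)\,dx+c\int_{\cC_0}\cQ(u)\,dp-C,
\]
with $c$ and $C$ independent of $u$ and $R$.
\end{proposition}

\subsection{Expansion around $V$}
Write $e(v)=\frac12|v_t|^2+W(v)$. With $f$ as in \eqref{f}, define on each slice
\[
 G(v)=\int_I\big(e(v)\mu+f\cdot v\big)dt,\qquad \cG(v)=G(v)-G(V)+\frac12\int_I|\nabla(v-V)|_t^2\,\mu\,dt.
\]
By the definition of $f$, the map $V(p,\cdot)$ is a critical point of $G$. Expanding $|\nabla v|_t^2$ and using \eqref{Vprop} and \eqref{f}, we find for $|v|\leq M$
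\begin{equation}\label{identity}
 \begin{split}
 &\int_I\Big(\frac12|Dv|^2+W(v)-\frac12|DV|^2-W(V)\Big)\mu\,dt\\
 &\qquad=\cG(v)+\dv\int_I(v-V)\cdot\nabla^tV\,\mu\,dt+O(r^{-n}).
 \end{split}
\end{equation}

\begin{lemma}\label{lem:expansion}
Let $v=V^s+\xi$ over an open subset of $\cC_0$, where $s$ and $\xi$ are locally Lipschitz and satisfy the last three conditions in \eqref{decomp}. Assume $|v|\leq M$. Then
\begin{equation}\label{two-sided}
 c\,\Xi-\mathrm{err}\leq\cG(v)-\frac\sigma2\big(|\nabla s|^2-|A|^2s^2\big)\leq C\,\Xi+\mathrm{err},
\end{equation}
where $\mathrm{err}=C(\|\xi\|+r^{-1/2})|\nabla s|^2+Cr^{-5/2}s^2$. Moreover $G(v)-G(V)\geq-C\ell^2/r^2$. The constants do not depend on $\kappa$.
\end{lemma}

\begin{proof}
We begin with $G$. Since $V_t^s$ is supported inside $I$,
\[
 G(V^s)=\int e(V)(t)\,\mu(t+s)\,dt+\int_If\cdot V^sdt.
\]
The first derivative in $s$ vanishes at $s=0$. The second derivative is $-\sigma|A|^2+O(\ell r^{-3})$, by \eqref{fermi}, \eqref{Vprop} and \eqref{f}. Thus
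\[
 G(V^s)-G(V)=-\tfrac\sigma2|A|^2s^2+O(r^{-5/2}s^2).
\]

The first variation of $G$ at $V^s$ in the direction $\xi$ is $\int_I(f_0-f_s)\cdot\xi\,dt$, where
\[
 f_s=\mu\,(V_{tt}-W_u(V))^s+\mu_tV_t^s.
\]
Since $\|\partial_sf_s\|\leq C\ell r^{-2}$, its absolute value is at most $r^{-1/2}\|\xi\|^2+Cr^{-5/2}s^2$.

The remaining part of $G(v)-G(V^s)$ is
\[
 \frac12\int_I\big(|\xi_t|^2+W_{uu}(U^s)\xi\cdot\xi\big)dt+O(r^{-1/2}+\|\xi\|)\,\|\xi\|^2_{H^1(I)},
\]
because $\int_I|\xi|^3\leq C\|\xi\|\,\|\xi\|_{H^1(I)}^2$. We have $I-s\supset(-\ell/3,\ell/3)$, and \eqref{decomp} gives $|\int_I\xi\cdot(U')^s|\leq Cr^{-1/2}\|\xi\|$. By Lemma \ref{lem:1d}, this part is comparable to $\|\xi\|^2_{H^1(I)}$ if $\kappa$ is small and $r_0$ is large. In particular $G(v)-G(V)\geq-C\ell^2/r^2$.

For the tangential term, write
\[
 \nabla(v-V)=-V_t^s\nabla s+\nabla\xi+\big((\nabla V)^s-\nabla V\big).
\]
The last bracket has norm at most $Cr^{-3/2}|s|$. Differentiating the orthogonality condition in \eqref{decomp} gives
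\[
 \Big|\int_IV_t^s\cdot\nabla\xi\,dt\Big|\leq C\|\xi\|(|\nabla s|+r^{-1}).
\]
Also $\|V_t^s\|^2=\sigma+O(r^{-1/2})$, and $\mu|\cdot|_t^2=(1+O(r^{-1/2}))|\cdot|^2$ on $I$. Hence
\[
 \int_I|\nabla(v-V)|_t^2\mu\,dt=\sigma|\nabla s|^2+\|\nabla\xi\|^2+O(r^{-1/2}\Xi+\mathrm{err}).
\]
Adding the estimates proves \eqref{two-sided}.
\end{proof}

\subsection{The calibration on a slice}
Put
\[
 \cE(u)=\int_Ie_X(u)\mu\,dt\geq0,\qquad\cD=\cE(u)-\cE(V),
\]
and define a tangent field on $\cC_0$ by
\[
 F=\int_I\big(w\cdot\nabla^tV-(\Phi(u)-\Phi(V))X'\big)\mu\,dt.
\]

\begin{lemma}\label{lem:all slices}
The field $F$ is continuous, and its distributional divergence is locally bounded. On almost every slice,
\begin{gather}
 \cE(V)\leq C\ell/r^2,\label{EV}\\
 \cE(u)\geq\Big(1-C\frac{\ell^2}{r^2}\Big)\int_Ie(u)\mu\,dt+\frac13\|\nabla u\|^2-\sigma,\label{crude}\\
 \cD-\dv F\geq\cG(u)-Cr^{-n}.\label{flux}
\end{gather}
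\end{lemma}

\begin{proof}
We have $X\cdot D\Phi(u)=X^0\partial_t\Phi(u)+X'\cdot\nabla\Phi(u)$ and $|\mu X^0-1|\leq Ct^2/r^2$. As $U$ is a critical point of the action,
\begin{equation}\label{eV}
 \int_Ie(V)\mu\,dt=\sigma+O(\|V-U\|_{H^1(\R)}^2+r^{-2})=\sigma+O(\ell/r^2).
\end{equation}
Moreover $\int_I\partial_t\Phi(V)\,dt=\sigma$, and all other contributions to $\cE(V)$ are $O(r^{-2})$. This proves \eqref{EV}.

Inequality \eqref{crude} follows from $\int_I\partial_t\Phi(u)\,dt\leq\sigma$, from $|\partial_t\Phi(u)|\leq e(u)$, and from
\[
 |X'\cdot\nabla\Phi(u)|\leq\tfrac1{10}|\nabla u|^2+C\ell^2r^{-2}W(u).
\]

Finally let $\varpi=\Phi(u)-\Phi(V)$. Since $X$ is divergence free, $\mu X\cdot D\varpi=\partial_t(\mu\varpi X^0)+\dv(\mu\varpi X')$. Therefore, in the sense of distributions,
\begin{align*}
 -\int_IX\cdot D\varpi\,\mu\,dt={}&-\dv\int_I\varpi X'\mu\,dt\\
 &-\big[\mu\varpi(X^0-X'\cdot\nabla\ell)\big]_{t=\ell}+\big[\mu\varpi(X^0+X'\cdot\nabla\ell)\big]_{t=-\ell}.
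\end{align*}
The second line is nonnegative, because $\varpi\leq0$ at $t=\ell$ and $\varpi\geq0$ at $t=-\ell$. Adding this identity to \eqref{identity} shows that $\dv F$ is locally bounded, and gives \eqref{flux}.
\end{proof}

\begin{lemma}\label{lem:adapted}
On adapted slices let $H=\frac\sigma2s^2Z_0-F$. Almost everywhere on these slices,
\begin{gather}
 \cD+\dv\Big(\frac\sigma2s^2Z_1-F\Big)\geq c\Big(\Xi+|\nabla s+sZ_1|^2+\frac{s^2}{r^2\log^2r}\Big)-Cr^{-n},\label{good}\\
 \min\{\cD,\ \cD+\dv H\}\geq\max\Big\{cK-C\frac{\ell^2}{r^2},\ -\frac{C\ell^2}{r^2\log^2r}\Big\},\label{both}\\
 |H|\leq\frac{C\ell^2}{r\log^{3/2}r}.\label{match}
\end{gather}
\end{lemma}

\begin{proof}
Let $Z$ be $Z_0$ or $Z_1$, and $q=\nabla s+sZ$. We use Jacobi's identity
\[
 |\nabla s|^2-|A|^2s^2+\dv(s^2Z)=|q|^2+s^2(\dv Z-|Z|^2-|A|^2).
\]
In the error term of \eqref{two-sided} we have $|\nabla s|^2\leq2|q|^2+Cs^2/r^2$. The product $\|\xi\|s^2/r^2$ is bounded by a small multiple of $\Xi$ plus $Cr^{-3}s^2$. We now fix $\kappa$ so small that the term $\|\xi\||q|^2$ is absorbed. Then \eqref{flux} gives
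\[
 \cD+\dv\Big(\frac\sigma2s^2Z-F\Big)\geq c(\Xi+|q|^2)+\frac\sigma2s^2\big(\dv Z-|Z|^2-|A|^2-Cr^{-5/2}\big)-Cr^{-n}.
\]
By \eqref{hardy}, this proves \eqref{good}, and also \eqref{both} for $\cD+\dv H$.

For $\cD$ itself, \eqref{EV} gives $\cD\geq-C\ell/r^2$. Also $\int_Ie(u)\mu\,dt=G(u)-G(V)+\sigma+O(\ell/r^2)$ by \eqref{eV}. Inserting this in \eqref{crude} and using $G(u)-G(V)\geq-C\ell^2/r^2$, we get
\[
 \cD\geq\tfrac13\cG(u)-C\ell^2/r^2\geq cK-C\ell^2/r^2.
\]

It remains to prove \eqref{match}. The function $\Phi$ is Lipschitz on bounded sets, and $\|\xi\|_{L^1(I)}\leq C\ell^{1/2}$. So $\Phi(u)-\Phi(V)$ differs from $\sigma(\mathbf 1_{\{t>s\}}-\mathbf 1_{\{t>0\}})$ by at most $C\ell^{1/2}$ in $L^1(I)$. Hence
\[
 F=\sigma\int_0^sX'\mu\,dt+O(\ell^{3/2}/r),
\]
and \eqref{match} follows from \eqref{Xexp}.
\end{proof}

\subsection{Good and bad slices}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
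On adapted slices set
\[
 \chi=\vartheta\Big(\frac{\|\xi\|}\kappa\Big)\vartheta\Big(\frac{2|s|}\ell\Big),\qquad
 \omega=\frac{\ell^2}{16}-\vartheta\Big(\frac{\|\xi\|}\kappa\Big)\Big(\frac{\ell^2}{16}-s^2\Big)_+,
\]
and on the other slices set $\chi=0$ and $\omega=\ell^2/16$. The adapted slices with $\|\xi\|\leq\kappa$ and $|s|\leq\ell/2$ form a relatively closed set, so $\chi$ and $\omega$ are locally Lipschitz. Define
\[
 Y=\chi H+\frac\sigma2\,\omega\,(Z_1-Z_0),\qquad P=\cD+\dv Y.
\]
The field $Y$ vanishes on slices where $u=V$, and it is bounded on $\{r=r_0\}$ independently of $u$. Thus $|\int_{\cC_0}\dv Y|\leq C$. Moreover $X$ is divergence free, and $e_X(V)$ vanishes outside the union of $\cU$ and a fixed ball. Therefore
\[
 J(u;B_R)-J(V;B_R)=\int_{\R^n}\big(e_X(u)-e_X(V)\big)dx\geq\int_{\R^n\setminus\cU}e_X(u)\,dx+\int_{\cC_0}P\,dp-C.
\]
It suffices to show that
\begin{equation}\label{pointwise}
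 P\geq c\,\cQ(u)-Cr^{-n}\qquad\text{almost everywhere on }\cC_0.
\end{equation}

We distinguish four kinds of slices, and use that two Lipschitz functions have the same gradient almost everywhere on the set where they agree. Note that $\Theta\leq C\ell^2$ on all slices, and that $\|Du\|^2\leq C(1+K)$ on adapted ones.

\smallskip
\emph{Good slices: adapted, with $\|\xi\|\leq\kappa/2$ and $|s|\leq\ell/4$.} Here $\chi=1$ and $\omega=s^2$, so $P$ is the left-hand side of \eqref{good}. From $w=V^s-V+\xi$ we get $\Theta\leq C(s^2+\ell^2\Xi)$. Also $|\nabla s|^2\leq2|\nabla s+sZ_1|^2+Cs^2/r^2$. Hence \eqref{good} implies \eqref{pointwise}.

\smallskip
\emph{Type I: adapted, with $\|\xi\|\leq\kappa/2$ and $\ell/4<|s|<\ell/2$.} Here $\omega=\ell^2/16$, and
\[
 P=\big[\chi(\cD+\dv H)+(1-\chi)\cD\big]+\nabla\chi\cdot H+\frac\sigma{32}\dv\big(\ell^2(Z_1-Z_0)\big).
\]
Since $|\nabla\chi|\leq C(K^{1/2}/\ell+1/r)$, \eqref{match} gives
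\[
 |\nabla\chi\cdot H|\leq\frac C{\log^{3/2}r}\Big(K+\frac{\ell^2}{r^2}\Big).
\]
The square bracket satisfies both bounds in \eqref{both}. Take their convex combination in which the first has weight $C'\log^{-3/2}r$, with $C'$ large. Then the terms containing $K$ are absorbed, and \eqref{gain} gives
\[
 P\geq\frac{c\,\ell^2}{r^2\log r}-\frac{C\ell^2}{r^2\log^{3/2}r}.
\]
The first bound in \eqref{both} alone gives $P\geq cK-C$. For large $r_0$ we conclude that
\begin{equation}\label{bad}
 P\geq\max\Big\{\frac{c\,\ell^2}{r^2\log r},\ c\|Du\|^2-C\Big\}.
\end{equation}
These slices lie outside $\cA$, so \eqref{bad} implies \eqref{pointwise}.

\smallskip
\emph{Type II: adapted, with $\kappa/2<\|\xi\|<\kappa$ and $|s|<\ell/2$.} We have $\nabla\|\xi\|^2=2\int_I\xi\cdot\nabla\xi\,dt+O(\ell/r)$, and so $|\nabla\chi|+\ell^{-2}|\nabla\omega|\leq C(1+K^{1/2})$. Using \eqref{both}, \eqref{match}, \eqref{gain} and $\omega\geq0$, we obtain
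\[
 P\geq cK-C\frac{\ell^2}r(1+K^{1/2}).
\]
Now $K\geq\kappa^2/4$ and $\ell^2/r=r^{-1/10}$. Thus $P\geq c(1+K)$ for large $r_0$, which implies \eqref{pointwise}.

\smallskip
\emph{Type III: all remaining slices.} Here $\chi=0$ and $\omega=\ell^2/16$. By \eqref{EV} and \eqref{gain},
\[
 P\geq\cE(u)+\frac{c\,\ell^2}{r^2\log r}.
\]
Together with $\cE(u)\geq0$ and \eqref{crude}, this gives \eqref{bad} again. These slices also lie outside $\cA$, and \eqref{pointwise} follows.
\end{proof}

\begin{corol}\label{cor:entire}
There is a smooth entire minimizer $u$ with $|u|\leq M$ such that, for both choices of $\Phi$,
\begin{equation}\label{finite}
 \int_{\R^n\setminus\cU}e_X(u)\,dx+\int_{\cC_0}\cQ(u)\,dp\leq C.
\end{equation}
\end{corol}

\begin{proof}
Let $u_R$ minimize $J(\cdot\,;B_R)$ with the boundary values of $V$. Projection onto $\{|v|\leq M\}$ does not increase the energy, so we may take $|u_R|\leq M$. Then $u_R$ is smooth up to the boundary, and its extension by $V$ is Lipschitz. Since $J(u_R;B_R)\leq J(V;B_R)$, Proposition \ref{prop:lower} gives \eqref{intro:tight}, and also \eqref{finite} for $u_R$.

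By interior estimates, a subsequence converges in $C^2_{\rm loc}$ to an entire minimizer $u$. A slice that belongs to $\cA$ for $u$ also belongs to $\cA$ for $u_R$ when $R$ is large, and there $s$, $\nabla s$ and $\Xi$ converge. Hence \eqref{finite} passes to the limit, by Fatou's lemma and the local weak convergence of $D\Phi(u_R)$.
\end{proof}

\section{Localization and good radius}\label{sec:loc}

From now on $u$ is the minimizer of Corollary \ref{cor:entire}. We keep the notation $w,\mathsf d,s,\xi,\Xi,K,\Theta$ for the quantities associated with it.

\begin{proposition}[Localization of the interface]\label{prop:loc}
There are $c,C>0$ such that
\begin{equation}\label{decay}
 |u(x)-a_\pm|+|Du(x)|\leq Ce^{-c|t(x)|}\qquad\text{whenever }\pm t(x)\geq C(1+|x|)^{4/9}.
\end{equation}
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{R4}
 \int_{B_R}|t(x)|\,|w|^2dx\leq CR^4,\qquad R\geq2.
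\end{equation}
By \eqref{finite}, the part of this integral in $\cU$ is at most $CR^2\log^2R$.

Let $\Omega=E_-\setminus\overline\cU$, $\Phi=\Phi_-$ and $\zeta=(R^2-|x|^2)_+$. Multiply the inequality $X\cdot D\Phi(u)\geq-e_X(u)$ by $\zeta$, and integrate by parts in $\Omega$. With \eqref{star} this gives
\[
 c\int_{\Omega\cap B_R}|t(x)|\,\Phi(u)\,dx\leq R^2\int_\Omega e_X(u)\,dx+R^2\int_{\partial\Omega\cap B_R}\Phi(u)\,d\mathcal H^{n-1}.
\]
The boundary of $\Omega$ consists of a fixed compact piece and of the face $\{t=-\ell\}$. On that face $\Phi(u)\leq C\Theta/\ell^2$. By \eqref{finite}, the right-hand side is therefore at most $CR^4$. Outside a fixed ball we have $V=a_-$ in $\Omega$, and there $\Phi(u)\geq c|w|^2$ by \eqref{dW}. The same argument applies in $E_+$, with $\sigma-\Phi_+$ and $-X$ in place of $\Phi_-$ and $X$. This proves \eqref{R4}.

Fix a small $\eta>0$. Let $x\in E_\pm$ with $d=|t(x)|$ large, and suppose that $|u(x)-a_\pm|>2\eta$. Since $Du$ is bounded, Proposition \ref{prop:density} applies. It shows that $|u-a_\pm|>\eta$ on a subset of $B_{d/2}(x)$ of measure at least $cd^n$. In that ball $|V-a_\pm|\leq\eta/2$, so \eqref{R4} yields $d^{n+1}\leq C|x|^4$.

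As $n\geq8$, it follows that $|u-a_\pm|\leq2\eta$ wherever $\pm t(x)\geq C(1+|x|)^{4/9}$. In this region $\Delta|u-a_\pm|^2\geq c|u-a_\pm|^2$. The scalar comparison principle on the balls $B_{d/2}(x)$, together with interior gradient estimates, gives \eqref{decay} with a larger $C$.
\end{proof}

\begin{lemma}\label{lem:far}
All slices with sufficiently large $r$ belong to $\cA$, and $\|\xi\|\to0$ uniformly as $r\to\infty$.
\end{lemma}

\begin{proof}
The derivatives of $u$ solve a linear elliptic system with bounded coefficients, so $|Du(x)|^2\leq C\int_{B_1(x)}|Du|^2$. We integrate this along a slice, and use the bound on $Du$ near its two ends. The last term in $\cQ(u)$ then gives $\|Du\|^2\leq C$ on every distant slice. Consequently
\begin{equation}\label{lipschitz}
 |\mathsf d(p)-\mathsf d(p')|\leq C\dist_\cC(p,p')+o(1)\qquad\text{for }\dist_\cC(p,p')\leq1,\ r\to\infty.
\end{equation}

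Suppose that $\mathsf d(p)<\kappa$. By \eqref{decay}, the optimal translation is $O(r^{4/9})=o(\ell)$. So for large $r$ we have $p\in\cA$ and $\|\xi\|=\mathsf d(p)$. Thus $\int_{\{\mathsf d<\kappa\}}\mathsf d^2\,dp<\infty$, by \eqref{finite}. In view of \eqref{lipschitz}, the level set $\{\mathsf d=\eta\}$ is bounded for every $\eta\in(0,\kappa)$.

On the other hand $\mathsf d^2\leq\Theta$, and $r^{-2}\log^{-2}r$ is not integrable on $\cC_0$. Hence \eqref{finite} gives $\liminf_{r\to\infty}\mathsf d=0$. Since $\mathsf d$ is continuous and $\Sigma$ is connected, $\mathsf d\to0$ at infinity.
\end{proof}

Fix $p_0\in\cC$ with $R=|p_0|$ large, and let $\cB_\rho$ be the geodesic ball of radius $\rho$ in $\cC$ centered at $p_0$. There is $c_0=c_0(\cC)\in(0,\frac12)$ such that, for $\rho\leq c_0R$, the Poincar\'e inequalities and the interior estimates for harmonic functions hold on $\cB_\rho$ with uniform constants. Put
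\[
 \bar s(\rho)=\frac1{|\cB_\rho|}\int_{\cB_\rho}s,\qquad\Psi(\rho)=\rho^{3-n}\int_{\cB_\rho}K,\qquad \eta_R=R^{-1/2}+\sup_{r\geq R/2}\|\xi\|.
\]
The hypersurface $\{t=\bar s(\rho)\}$ is the approximating sharp interface at scale $\rho$. By Lemma \ref{lem:far}, $\eta_R\to0$ as $R\to\infty$.

\begin{proposition}[Passage to a smaller scale]\label{prop:step}
There is $C_2$ such that, for large $R$, $8\leq\rho\leq c_0R$ and $0<\theta\leq\frac14$,
\begin{gather}
 \begin{split}
 \Psi(\theta\rho)\leq{}&C_2\Big[\theta^2+\theta^{3-n}\Big(\eta_R+\frac1\rho+\frac{\rho^2}{R^2}\Big)\Big]\Psi(\rho)\\
 &+C_2\theta^{3-n}\frac{\rho^2}{R^2}\big(\bar s(\rho)^2+R^{2-n}\big),
 \end{split}\label{step1}\\
 |\bar s(\theta\rho)-\bar s(\rho)|\leq C_2\theta^{(1-n)/2}\Psi(\rho)^{1/2}.\label{step2}
\end{gather}
\end{proposition}

\begin{proof}
Estimate \eqref{step2} follows from the Poincar\'e inequality. To prove \eqref{step1}, choose a good radius $\rho'\in[\rho/2,\rho-1]$, that is, one with
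\[
 \int_{\cB_{\rho'+1}\setminus\cB_{\rho'}}K\leq\frac C\rho\int_{\cB_\rho}K.
\]
Let $h$ be harmonic in $\cB_{\rho'}$ with $h=s$ on the boundary. Then $|h|\leq\sup_{\cB_\rho}|s|=O(R^{4/9})$. Define
\[
 v=\begin{cases}V^h&\text{over }\cB_{\rho'},\\ V^s+\dist_\cC(p,\cB_{\rho'})\,\xi&\text{over }\cB_{\rho'+1}\setminus\cB_{\rho'}.\end{cases}
\]
By \eqref{decay}, both $u$ and $v$ are within $Ce^{-c\ell}$ of $a_\pm$, with their first derivatives, for $\ell/2\leq\pm t\leq\ell$. So we can interpolate linearly between $v$ and $u$ for $\ell-1\leq|t|\leq\ell$, at a cost $O(R^{-n})$ on each slice. The result is a competitor for $u$, and \eqref{identity} gives
\[
 \int_{\cB_{\rho'+1}}\cG(u)\leq\int_{\cB_{\rho'+1}}\cG(v)+C\rho^{n-1}R^{-n}.
\]

We apply the lower bound in \eqref{two-sided} to $u$ and the upper bound to $v$. On $\cB_{\rho'}$ we have $\int|\nabla s|^2-\int|\nabla h|^2=\int|\nabla(s-h)|^2$. By the Poincar\'e inequalities,
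\[
 \int_{\cB_\rho}s^2+\int_{\cB_{\rho'}}h^2\leq C\rho^{n-1}\bar s(\rho)^2+C\rho^2\int_{\cB_\rho}K.
\]
Therefore
\[
 \int_{\cB_{\rho'}}\big(|\nabla(s-h)|^2+\Xi\big)\leq C\Big(\eta_R+\frac1\rho+\frac{\rho^2}{R^2}\Big)\int_{\cB_\rho}K+C\frac{\rho^{n-1}}{R^2}\big(\bar s(\rho)^2+R^{2-n}\big).
\]
Finally $\int_{\cB_{\theta\rho}}|\nabla h|^2\leq C\theta^{n-1}\int_{\cB_\rho}K$, because $h$ is harmonic. Adding the last two estimates gives \eqref{step1}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $u_\lambda=u$ be the minimizer that Corollary \ref{cor:entire} associates with $V=V_\lambda$. We iterate Proposition \ref{prop:step}. Fix $\theta\leq\frac14$ with $C_2\theta\leq\frac14$, and put
\[
 \Lambda=1+\frac{C_2\theta^{(1-n)/2}}{1-\sqrt\theta}.
\]
Next fix $\rho_*\geq8/\theta$ large and $\tau\in(0,c_0]$ small, so that for all large $R$
\begin{equation}\label{choices}
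 C_2\theta^{3-n}(\eta_R+\rho_*^{-1}+\tau^2)\leq\frac\theta4,\qquad C_2\theta^{3-n}\tau^2(\Lambda^2+1)\leq\frac\theta2.
\end{equation}
Set $\rho_k=\theta^k\tau R$, and stop at the first index $N$ with $\rho_N<\rho_*$. Then $8\leq\rho_N<\rho_*$. At the initial scale, \eqref{finite} and Lemma \ref{lem:far} give
\[
 \delta^2:=\Psi(\rho_0)+\bar s(\rho_0)^2+R^{2-n}\leq CR^{3-n}\log^2R.
\]

We claim that
\begin{equation}\label{induction}
 \Psi(\rho_k)\leq\theta^k\delta^2,\qquad|\bar s(\rho_k)|\leq\Lambda\delta,\qquad0\leq k\leq N.
\end{equation}
This is clear for $k=0$. Suppose it holds up to some $k<N$. By \eqref{step1} and \eqref{choices},
\[
 \Psi(\rho_{k+1})\leq\frac\theta2\,\theta^k\delta^2+\frac\theta2\,\theta^{2k}\delta^2\leq\theta^{k+1}\delta^2.
\]
Summing the displacements \eqref{step2}, we also get
\[
 |\bar s(\rho_{k+1})|\leq\delta+C_2\theta^{(1-n)/2}\sum_{i=0}^k\theta^{i/2}\delta\leq\Lambda\delta.
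\]
This proves \eqref{induction}.

At the terminal scale, \eqref{induction} and the Poincar\'e inequality give
\[
 \int_{\cB_8}\|w\|^2\leq C\int_{\cB_{\rho_N}}\big(s^2+\|\xi\|^2\big)\leq C\delta^2.
\]
Over $\cB_8$ we have $|\Delta w|\leq C|w|+CR^{-n}$. Interior estimates now yield $|w(p_0,t)|\leq C\delta$ for $|t|\leq\ell/2$. Farther from the cone $V=a_\pm$, and \eqref{decay} applies. Since $p_0$ was arbitrary,
\begin{equation}\label{final}
 |u_\lambda(x)-V_\lambda(x)|\leq C|x|^{-(n-3)/2}\log|x|\qquad\text{for }|x|\geq2.
\end{equation}
Together with $V_\lambda-U\in\cT^1$ and $n\geq8$, this proves \eqref{main:uniform}. It also proves \eqref{main:blowdown}, because $\int_{B_R}|V_\lambda-u_\cC|\,dx\leq CR^{n-1}$.

Finally, suppose that $u_\lambda(\cdot+z)=u_{\lambda'}$ for some $z\in\R^n$. Evaluate at $Rp+t\nu(p)$, with $p\in\Sigma$, and let $R\to\infty$. By \eqref{main:uniform}, $U(t+z\cdot\nu(p))=U(t)$ for all $t$, so $z\cdot\nu\equiv0$. Thus $\cC$ is invariant under translations in the direction $z$. Its singularity is isolated, and therefore $z=0$.

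Now \eqref{finite}, applied with $\lambda$ and with $\lambda'$, shows that $\|V_\lambda-V_{\lambda'}\|^2/(r^2\log^2r)$ is integrable on $\cC$ near infinity. By \eqref{Vprop},
\[
 \|V_\lambda-V_{\lambda'}\|^2=\big(\sigma(\lambda-\lambda')^2+o(1)\big)j^2.
\]
But $j^2/(r^2\log^2r)$ is not integrable near infinity, in either case of \eqref{jacobi}. Hence $\lambda=\lambda'$, and the proof of Theorem \ref{thm:main} is complete. \qed

\end{document}
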